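\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage{hyperref}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\les}{\lesssim}
\newcommand{\less}{\lessapprox}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
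\newcommand{\om}{\omega}

\begin{document}
\title[Sharp weighted $L^2$ estimates on fractal sets]{Sharp weighted $L^2$ estimates on fractal sets without frequency localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a weighted $L^2$ estimate on $\alpha$-dimensional sets for functions with Fourier support near a positively curved $C^{2,\vartheta}$ hypersurface in $\R^d$. It improves the bounds of Kim and of Du and Zhang, and it requires no lower-dimensional frequency localization. The exponent is optimal for this class of surfaces whenever $\alpha\geq\lfloor d/2\rfloor$. For the paraboloid, it determines the Fourier decay rate of fractal measures for all $\alpha$ when $d=5$, for $\alpha\geq 5/2$ when $d=4$, and for $\alpha\geq 2d/3$ in every dimension.
\end{abstract}

\maketitle

\section{Introduction}
Let $d=n+1\geq3$, and let $S\subset\R^d$ be a compact hypersurface with positive definite second fundamental form, of class $C^{2,\vartheta}$ for some $\vartheta>0$. We ask how much of the $L^2$ mass of a function with Fourier support in the neighborhood $N_{R^{-1}}(S)$ can lie on an $\alpha$-dimensional set.

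Such a function is a sum $f=\sum_{T\in\W}f_T$ of wave packets, adapted to tubes $T$ of radius $R^{1/2}$ and length $R$. It has \emph{$(R^{-1/2},m)$-concentrated frequencies} \cite{DORZ} if all these tubes make an angle $O(R^{-1/2})$ with one $m$-dimensional subspace. For a union of unit cubes $Y\subset B_R$, put
\[ \gamma_{\alpha,R}(Y)=\sup_{1\leq\rho\leq R}\sup_{B_\rho}\rho^{-\alpha}|Y\cap B_\rho|, \]
where $B_\rho$ is a cube of side $\rho$. We write $A\less B$ if $A\leq C_\eps R^\eps B$ for all $\eps>0$.

Suppose that $\gamma_{\alpha,R}(Y)\les1$ and that $f$ has $(R^{-1/2},m)$-concentrated frequencies, $2\le m\le d$. Du, Ou, Ren and Zhang \cite{DORZ} proved that $\|f\|_{L^2(Y)}^2\less R^{-\frac{d-\alpha}{m+1}}\|f\|_{L^2}^2$. For $\alpha<m$, Kim \cite[Theorem 1.1]{Kim} improved this to
\begin{equation}\label{eqn:Kim}
\|f\|_{L^2(Y)}^2\less R^{\frac{\alpha}{m}-\frac{d+1}{m+1}}\|f\|_{L^2}^2 ,
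\end{equation}
which for $m=d$ is the estimate of Du and Zhang \cite{DZ}. For $n/2\leq\alpha\leq d$, define
\[ s(d,\alpha)=\max_{1\leq j\leq d}s_j,\qquad s_j=\frac{\alpha+\min(\alpha,j)-n}{j+1}. \]
If $k$ is an integer with $1\le k\le n$ and $k\leq\alpha\leq k+1$, then
\begin{equation}\label{eqn:s}
s(d,\alpha)=\max\Big\{\frac{\alpha+k-n}{k+1},\ \frac{2\alpha-n}{k+2}\Big\}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $\frac{d-1}{2}\leq\alpha\leq d$, and let $Y\subset B_R$ be a union of unit cubes. If $\widehat f$ is supported in $N_{R^{-1}}(S)$, then
\[ \|f\|_{L^2(Y)}^2\less\gamma_{\alpha,R}(Y)\,R^{s(d,\alpha)-1}\|f\|_{L^2}^2 . \]
\end{theorem}

\begin{remark}
The exponent is strictly smaller than that in \eqref{eqn:Kim} for all $\frac{d-1}2\leq\alpha<\min(m,d-1)$, although no frequency concentration is assumed. At an integer $\alpha=m$ it equals $-\frac{d-\alpha}{m+1}$, so the concentration hypothesis in \eqref{eqn:Kim} can simply be deleted.
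\end{remark}

\begin{remark}
The theorem in \cite{Kim} is stated for $C^2$ surfaces and records finer density parameters of $Y$. We need a H\"older continuous second derivative, and our comparison concerns sets that are $\alpha$-dimensional at every scale.
\end{remark}

Multiplying a Schr\"odinger solution by a band-limited cutoff to $|t|\les R$ gives the following special case.

\begin{theorem}\label{thm:Schrodinger}
Let $\frac n2\leq\alpha\leq n+1$, and let $Y\subset B_R\subset\R^{n+1}$ be a union of unit cubes. If $\widehat g$ is supported in the unit ball of $\R^n$, then
\[ \|e^{it\Delta}g\|_{L^2(Y)}^2\less\gamma_{\alpha,R}(Y)\,R^{s(n+1,\alpha)}\|g\|_{L^2}^2 . \]
\end{theorem}

The corresponding exponent in \cite{DZ} is $\alpha/d$, whereas $s(d,\alpha)=2-d/\alpha+O(1/d)$. The case $n=2$ of Theorem \ref{thm:Schrodinger} was recently proved by Zhao and Zhao \cite{ZZ}. The next result describes when the exponent is best possible.

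\begin{prop}\label{prop:sharp}
Let $\frac n2\le\alpha<d$, choose $j$ with $s_j=s(d,\alpha)$, and let $s'<s_j$.
\begin{enumerate}[label=(\roman*)]
\item If $\alpha\geq d-j$, there is a surface $S$ as above for which Theorem \ref{thm:main} fails with $s'$ in place of $s(d,\alpha)$, even for $(R^{-1/2},j)$-concentrated frequencies. Such a $j$ exists whenever $\alpha\geq\lfloor d/2\rfloor$.
\item If $(j-1)(1-s_j)\geq n-\alpha$, one can take $S$ to be the truncated paraboloid. Such a $j$ exists if $d\in\{3,5\}$, if $d=4$ and $\alpha\geq5/2$, and if $\alpha\geq2d/3$.
\end{enumerate}
In all the listed cases one can take $j\leq\lfloor\alpha\rfloor+1$.
\end{prop}

Thus $s(d,\alpha)-1$ is the optimal replacement for the exponent in \eqref{eqn:Kim}, for our class of surfaces, whenever $\lfloor d/2\rfloor\leq\alpha<m$. For $m=d$ and $\alpha\leq n/2$ the optimal exponent is $-1$, so the problem without concentration is solved for this class in all odd dimensions. We do not know whether Theorem \ref{thm:main} is sharp when $d$ is even and $\frac{d-1}2<\alpha<\frac d2$. Nor do we determine the exponent for the sphere, or for the paraboloid outside the range of (ii).

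Theorem \ref{thm:main} also improves Kim's weighted refined decoupling estimate for $\alpha$-dimensional sets. Let $p_m=\frac{2(m+1)}{m-1}$. We say that a union of $R^{1/2}$-cubes has \emph{multiplicity} at most $M$ if each cube meets at most $M$ of the dilated tubes $R^{\eps_1}T$, $T\in\W$. Here $\eps_1>0$ is small in terms of $\eps$.

\begin{theorem}\label{thm:refined}
Let $2\leq m\leq d$ and $\frac n2\leq\alpha\leq d$. Let $f=\sum_{T\in\W}f_T$ have $(R^{-1/2},m)$-concentrated frequencies, and let $Y\subset B_R$ be a union of unit cubes contained in a set of multiplicity at most $M$. Then for $2\leq p\leq p_m$,
\[ \|f\|_{L^p(Y)}\less\big(\gamma_{\alpha,R}(Y)R^{s(d,\alpha)-1}\big)^{\frac{m+1}{2}(\frac1p-\frac1{p_m})}M^{\frac12-\frac1p}\Big(\sum_{T\in\W}\|f_T\|_{L^p}^p\Big)^{\frac1p}. \]
\end{theorem}

\subsection*{Fourier decay of fractal measures}
Let $\beta_d(\alpha,S)$ be the supremum of those $\beta$ for which
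\[ \int_S|\widehat\mu(R\xi)|^2\,d\sigma(\xi)\les R^{-\beta}\|\mu\| \]
for all positive measures $\mu$ on the unit ball with $\mu(B_\rho)\leq\rho^\alpha$ for all $\rho>0$. For $d\geq4$ and $\alpha\geq n/2$, the best lower bound we know of is $\max(n/2,n\alpha/d)$, due to Mattila \cite{Mat} and Du and Zhang \cite{DZ}. Du \cite{Du} obtained upper bounds for the paraboloid and showed that they are attained for $\alpha\geq d-1$. Zhao and Zhao \cite{ZZ} showed that they are attained for all $\alpha$ when $d=3$.

\begin{theorem}\label{thm:decay}
For $\frac n2\leq\alpha<d$ we have $\beta_d(\alpha,S)\geq\alpha-s(d,\alpha)$. Equality holds for the truncated paraboloid in the range of Proposition \ref{prop:sharp}(ii).
\end{theorem}

We now describe the proof of Theorem \ref{thm:main}. Following wave packets from the unit scale upwards produces a random point of $Y$ and a random line through it. If the theorem fails, each line carries many different times, and the directions cannot be covered by few translates of a subspace. An incidence estimate then forces $Y$ to have too many points in some cube.

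Several parts of this scheme appear in the three-dimensional argument of \cite{ZZ}: paths of wave packets, the use of orthogonality to produce many times, a two-parameter family of boxes with a summation along antidiagonals, the local use of the Ren--Wang theorem \cite{RW}, and an addition theorem of Mann type. The combination of refined decoupling with Furstenberg estimates goes back to Wang and Wu \cite{WW}.

The difficulty in higher dimensions is the choice of coordinates in which to apply the planar theorem. In generic coordinates, a few coordinates carry all the entropy of the directions, and there the planar theorem gives no gain. The main new step, Lemma \ref{lem:highlow}, is a version of the high-low method \cite{GSW} for a Markov chain of boxes. It shows that either the positions are saturated along a subspace, or some linear functional on that subspace sees only a small part of the direction entropy. Iterating it gives a coordinate system in which the planar theorem loses nothing. Since these coordinates are found only afterwards, the wave packets must be selected so as to avoid all subspaces at once. This is done in Lemma \ref{lem:step}.

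Section \ref{sec:examples} contains the examples, and Section \ref{sec:consequences} deduces Theorems \ref{thm:refined} and \ref{thm:decay}. Section \ref{sec:entropy} collects the entropy tools, Section \ref{sec:incidence} proves the incidence estimate, and Section \ref{sec:proof} proves Theorem \ref{thm:main}. We write $e(x)=e^{2\pi ix}$, and $B^k_\rho$ for the cube of side $\rho$ centered at $0\in\R^k$.

\section{Sharp examples}\label{sec:examples}
The example in (ii) is Du's \cite{Du}, which builds on \cite{BBCRV,Bo}; see also \cite{DORZ,Kim}. In (i) we replace its lattice by an isotropic one and bend the surface through the dual lattice, an idea going back to Jarn\'ik \cite{Ja}; compare \cite{CZ}.

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Put $D=R^{(s_j-1)(j+1)/2}$. By the definition of $s_j$,
\begin{equation}\label{eqn:D}
R^{d/2}D\leq R^{\alpha/2},\qquad R^{(d+j)/2}D\leq R^{\alpha}.
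\end{equation}
Write $\xi=(\xi',\xi'')\in\R^{d-j}\times\R^{j-1}$, and let $S$ be the graph of $|\xi'|^2+\Phi(\xi'')$. Let $\Lambda\subset\R^j$ be a rectangular lattice of density $D$ with sides between $1$ and $R$. Suppose that $p_1,\dots,p_N$ are $R^{-1}$-separated points of the graph of $\Phi$ in one translate of the dual lattice. Take a Schwartz function $\phi$ with small Fourier support and $|\phi|\geq1$ on $B^d_2$, and set
\[ f(x',x'')=\phi(R^{-1/2}x',R^{-1}x'')\sum_\nu e(p_\nu\cdot x''),\qquad Y=B^{d-j}_{R^{1/2}}\times\big((\Lambda\cap B^j_R)+B^j_1\big). \]
Then $f$ has $(R^{-1/2},j)$-concentrated frequencies, and $|f|\gtrsim N$ on a fixed proportion of $Y$. Hence $\|f\|_{L^2(Y)}^2\gtrsim ND\|f\|_{L^2}^2$.

For (ii), let $\Phi(\xi'')=|\xi''|^2$, $\Delta^{j+1}=D$ and $\Lambda=\Delta^{-1}\Z^{j-1}\times\Delta^{-2}\Z$. The points $(\Delta a,\Delta^2|a|^2)$, $a\in\Z^{j-1}$, give $ND\sim\Delta^2=R^{s_j-1}$. Moreover
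\[ |Y\cap B_\rho|\les\min(\rho,R^{1/2})^{d-j}\max(1,\rho\Delta)^{j-1}\max(1,\rho\Delta^2). \]
By logarithmic convexity it suffices to compare this with $\rho^\alpha$ at $\rho=1,R^{1/2},R$. There \eqref{eqn:D} and the hypothesis of (ii) give $\gamma_{\alpha,R}(Y)\les1$.

For (i) we may assume $j\geq2$, since (ii) covers $j=1$. Let $\Lambda$ be a rotation of $q\Z^j$, where $q^{-j}=D$. Now $|Y\cap B_\rho|\les\min(\rho,R^{1/2})^{d-j}\max(1,\rho^jD)\les\rho^\alpha$. Fix a small $\vartheta>0$, and define $\Delta$ and $\tau$ by $\tau=\Delta^{2+\vartheta}$ and $\tau\Delta^{j-1}=cD$, with $c$ a small constant. Let $\mathcal N$ be the $\tau$-neighborhood of the paraboloid in $\R^j$ over a ball $O\subset\R^{j-1}$.

A random rotation and translation of $q^{-1}\Z^j$ has on average $q^j|\mathcal N|$ points in $\mathcal N$. The average number of pairs of such points at distance $O(\Delta)$ is
\[ \les q^j|\mathcal N|\sum_{v\in q^{-1}\Z^j,\ 0<|v|\les\Delta}\frac{\tau}{|v|}\les cq^j|\mathcal N|. \]
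So for some choice there are $N\gtrsim_O\tau/D$ points of $\mathcal N$ with $\Delta$-separated projections. Adding to $|\xi''|^2$ disjoint bumps of width $\Delta$ and height $O(\tau)$ makes the graph pass through them. This perturbation is $O(1)$ in $C^{2,\vartheta}$ and $o(1)$ in $C^2$. Doing this over a sequence of separated balls $O$, for a rapidly increasing sequence of $R$, gives a single surface. On it $ND\gtrsim_O\tau\sim R^{s_j-1-O(\vartheta)}$, which proves (i).

It remains to check the listed ranges. By \eqref{eqn:s} we can take $j\in\{k,k+1\}$, where $k=\lfloor\alpha\rfloor$. If $k\geq\lfloor d/2\rfloor$, then $\alpha\geq d-j$ unless $j=k=n/2$, and in that case $s_{k+1}\geq s_k$. Since $(j+1)(1-s_j)\geq d-\alpha$, the hypothesis of (ii) holds whenever $s_j\geq1/2$. This covers $\alpha\geq2d/3$, as well as $d=4$, $\alpha\geq5/2$ and $d=5$, $\alpha\geq3$. In the remaining cases, $d=3$, $\alpha<2$ and $d=5$, $\alpha<3$, it holds by direct substitution with $j=(d+1)/2$.
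\end{proof}

\section{Weighted refined decoupling and Fourier decay}\label{sec:consequences}
We use the following form of refined decoupling, from \cite[Theorem 4.2]{GIOW} for $m=d$ and \cite[Theorem 1.2(a)]{DORZ} in general.

\begin{theorem}\label{thm:dec}
Let $2\leq m\leq d$, and let $f=\sum_{T\in\W}f_T$ have $(R^{-1/2},m)$-concentrated frequencies. If $\Omega\subset B_R$ has multiplicity at most $M$, then
\[ \int_\Omega|f|^{p_m}\less M^{\frac{2}{m-1}}\sum_{T\in\W}\|f_T\|_{L^{p_m}}^{p_m}. \]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:refined}]
We interpolate as in \cite{Kim}. By dyadic pigeonholing, we may assume that the wave packets have a common amplitude $a$. Then $(\sum_T\|f_T\|_q^q)^{1/q}\sim a(|T|\#\W)^{1/q}$ for every $q\geq2$. Let $b=(m+1)(\frac1p-\frac1{p_m})$. In H\"older's inequality $\|f\|_{L^p(Y)}\leq\|f\|_{L^2(Y)}^b\|f\|_{L^{p_m}(Y)}^{1-b}$, apply Theorems \ref{thm:main} and \ref{thm:dec} to the two factors.
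\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Let $\mu_R(E)=R^\alpha\mu(R^{-1}E)$. The union $Y_\la$ of the lattice unit cubes of $\mu_R$-measure $\sim\la$ satisfies $\gamma_{\alpha,R}(Y_\la)\les\la^{-1}$. Apply Theorem \ref{thm:main} to $\widehat{g\,d\sigma}$ times a band-limited cutoff to $B_R$, on translates of $Y_\la$. Local constancy at scale $1$ and a sum over dyadic $\la$ give $\int|\widehat{g\,d\sigma}|^2d\mu_R\less R^{s(d,\alpha)}\|g\|_{L^2(S)}^2$. The lower bound follows by Cauchy--Schwarz and duality. The upper bound is Du's \cite{Du}; it comes from the examples in Section \ref{sec:examples}, for which $|f|$ is essentially constant on a fixed proportion of $Y$.
\end{proof}

\section{Entropy of boxes along random lines}\label{sec:entropy}
\subsection{Conventions}
In this section and the next, random variables and subspaces depend on a parameter $\de$ which tends to $0$ along a sequence. Exponents of $\de$ are fixed, and constants in $\les$ may depend on them. We pass to subsequences so that all limits exist. Every random variable takes at most $\de^{-O(1)}$ values, and $H(A)$ is the limit of the Shannon entropy of $A$ divided by $\log(1/\de)$. Conditional entropy and mutual information $I$ are normalized in the same way.

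We write $A\preceq A'$, and say that $A'$ \emph{determines} $A$, if each value of $A'$ is compatible with at most $\de^{-o(1)}$ values of $A$. We call $A$ \emph{uniform} if it takes at most $\de^{-H(A)-o(1)}$ values, each with probability at most $\de^{H(A)-o(1)}$. A \emph{refinement of cost $c$} is a change of probability measure with density at most $\de^{-c-o(1)}$. We use three standard facts.
\begin{itemize}
\item A refinement of cost $c$ lowers the entropy of a uniform variable by an amount in $[0,c]$. If $c=0$, the variable stays uniform.
\item Any countable family of variables can be made uniform at cost $0$, by dyadic pigeonholing and a diagonal argument.
\item For finitely many uniform variables $A$, we can arrange at cost $0$ that every value has probability $\de^{H(A)+o(1)}$, by repeatedly deleting rare values. We call this \emph{cleaning}.
\end{itemize}

Powers of $\de$ are rounded to powers of $2$, and $[x]_y$ is the dyadic cube of side $\de^y$ containing $x$. A \emph{splitting} of $\R^n$ consists of orthonormal vectors $\zeta_1,\dots,\zeta_r$ and their orthogonal complement $U$. For $\by=(y_1,\dots,y_r,y_U)$, let
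\[ [x]_\by=\big([\zeta_1\cdot x]_{y_1},\dots,[\zeta_r\cdot x]_{y_r},[\pi_Ux]_{y_U}\big). \]
We write $\one_1,\dots,\one_r,\one_U$ for the coordinate vectors of $\R^{r+1}$, and identify a number with the corresponding constant vector.

For a bounded random vector $Z$, the function $F(\bv)=H([Z]_\bv\mid C)$ is Lipschitz. Since conditioning lowers entropy, its increments in one variable decrease when the other variables increase. Therefore
\begin{equation}\label{eqn:submodular}
\int_0^h\partial_iF(\bv+\tau)\,d\tau\leq F(\bv+h\one_i)-F(\bv)
\end{equation}
whenever $F$ is differentiable at almost every point of the segment.

\subsection{Boxes and Markov closures}
A \emph{system} is a bounded random pair $(P,\Xi)$, where $P=(X,t)\in\R^n\times[0,1)$ and $\Xi\in\R^n$. It describes a point and the line through it with velocity $\Xi$. Identify $[t]_z$ with its left endpoint, and let $X_z=X-(t-[t]_z)\Xi$ be the position of the line at that time. For $0\leq z\leq1$, define
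\[ \B(z,\by)=\big([t]_z,\,[\Xi]_{\by-z},\,[X_z]_\by\big),\qquad L=\B(0,1). \]
Thus $\B(z,\by)$ records a box of length $\de^z$ and widths $\de^{\by}$ along the line, together with its direction. We have
\begin{equation}\label{eqn:order}
\B(z,\by)\preceq\B(z',\by')\quad\text{if } z\leq z' \text{ and } \by-z\leq\by'-z'.
\end{equation}
The system is \emph{uniform} for a splitting if all the variables $([t]_z,[\Xi]_\bv,[X_z]_\by)$ are uniform. It suffices to arrange this for rational parameters.

Let $\by\leq1$, let $\pi=\{0=z_0<\dots<z_\ell=1\}$ be a partition, and put $\B_j=\B(z_j,\by)$. Define
\[ \X_\pi(\by)=\sum_{j\leq\ell}H(\B_j)-\sum_{j<\ell}H(\B_j,\B_{j+1})=H(\B_0)-\sum_{j<\ell}H(\B_j\mid\B_{j+1}). \]
This decreases when $\pi$ is refined and is continuous in the $z_j$. Hence it tends to $\X(\by):=\inf_\pi\X_\pi(\by)$ as the mesh tends to $0$.

The \emph{closure} $\M$ of $(\B_j)$ is the Markov chain whose consecutive pairs have the same laws as the pairs $(\B_j,\B_{j+1})$. It defines a new system, in which $P$ is a point of the last state and $\Xi$ is a velocity in the first. Along any path of $\M$, the time intervals and the velocity cubes are nested. Consecutive positions differ by $([t]_{z_{j+1}}-[t]_{z_j})\Xi+O(\de^\by)$. Consequently the boxes of the new system agree with the states up to boundedly many cells, and the path is determined by its endpoints. In particular,
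\begin{equation}\label{eqn:closure}
I_\M(\B_0;\B_\ell)=\X_\pi(\by).
\end{equation}

For $1\le i\leq r$, put
\[ \phi_i^h(z,\by)=H\big([X_z]_\by\bigm|[X_z]_{\by-h\one_i},[t]_z,[\Xi]_{\by-z}\big). \]
Part (ii) of the next lemma is a coordinatewise form of the summation along antidiagonals in \cite{ZZ}.

\begin{lemma}\label{lem:X}
\begin{enumerate}[label=(\roman*)]
\item We have $0\leq\X(\by)\leq I(\B(0,\by);\B(1,\by))\leq I(L;P)\le 2n$, and $\X(y)\geq H([P]_y)-y$ for $0\le y\le1$.
\item The function $\X$ is nondecreasing in each variable. If it is differentiable at almost every point of the segment from $\by-h$ to $\by$, then
\[ \int_0^h\partial_i\X(\by-\tau)\,d\tau\geq\sup_z\phi_i^h(z,\by). \]
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion of (i) follows from \eqref{eqn:closure} and the partition $\{0,1\}$. If $y\in\pi$, then $\X_\pi(y)=H([P]_y)-\sum_{z_j<y}H(\B_{j+1}\mid\B_j)$. Each term of the sum is at most $z_{j+1}-z_j$, which gives the second assertion.

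For (ii), let $\by\leq\by'$. Put $\widetilde\B_j=(\B_j,[\Xi]_{\by'-z_j})$, and let $\widetilde\X$ be the analogue of $\X_\pi$ for this chain. For its closure,
\[ \widetilde\X=I(\widetilde\B_0;\widetilde\B_\ell)\geq I(\B_0;\B_\ell)\geq\X_\pi(\by). \]
Let $\phi_j=H([X_{z_j}]_{\by'}\mid\widetilde\B_j)$. Given $(\widetilde\B_j,\widetilde\B_{j+1})$, each of $[X_{z_j}]_{\by'}$ and $[X_{z_{j+1}}]_{\by'}$ determines the other. Therefore
\[ \X_\pi(\by')-\widetilde\X\geq\sum_{j\leq\ell}\phi_j-\sum_{j<\ell}\min(\phi_j,\phi_{j+1})\geq\max_j\phi_j. \]
It follows that $\X(\by')-\X(\by)\geq H([X_z]_{\by'}\mid[X_z]_\by,[t]_z,[\Xi]_{\by'-z})$ for every $z$.

Apply this at $\by-\tau$ and add more conditioning. With $F(\bv)=H([X_z]_\bv\mid[t]_z,[\Xi]_{\by-z})$, we obtain $\partial_i\X(\by-\tau)\geq\partial_iF(\by-\tau\one_i)$ for almost every $\tau$. Now integrate.
\end{proof}

Being monotone in each variable, $\X$ is differentiable almost everywhere \cite{CC}.

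\subsection{The planar estimate}
A family $\mathcal P$ of dyadic $\Delta$-squares is a $(\Delta,b,C)$-set if each ball of radius $\rho\geq\Delta$ meets at most $C\rho^b\#\mathcal P$ of them. Dyadic $\Delta$-tubes are identified with squares by their slope and intercept.

\begin{theorem}[Ren--Wang {\cite[Theorem 4.1]{RW}}]\label{thm:RW}
For $a\in(0,1]$, $b\in(0,2]$ and $\eps>0$ there is $\eta>0$ such that the following holds for small $\Delta$. Let $\mathcal P$ be a $(\Delta,b,\Delta^{-\eta})$-set in the unit square. Suppose that each of its squares is met by a $(\Delta,a,\Delta^{-\eta})$-set of $\sim M$ tubes from a family $\T$. Then $\#\T\gtrsim M\Delta^{\eps-\min\{b,(a+b)/2,1\}}$.
\end{theorem}

\begin{lemma}\label{lem:planar}
Consider a uniform system and $1\le i\leq r$. For almost every $(z,\by)$ with $0<z<y_i$ and $\by<1$, the following holds. Let $C'=\B(z+h,\by+h-h\one_i)$. If $a,\sigma>0$ and
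\[ H([t]_{z+h}\mid\B(z,\by))\geq ah-o(h),\qquad H([\Xi]_{\by-z}\mid C')\geq\sigma h-o(h) \]
as $h\to0$, then $\phi_i^h(z,\by)\geq h\min(1,a+\sigma)-o(h)$ as $h\to0$ through powers of $2$.
\end{lemma}
\begin{proof}
Let $C=\B(z,\by-h\one_i)$. We may assume that $b=\partial_iH(\B(z,\by))$ exists. Fix a value of $C$, project to the $(\zeta_i,t)$-plane, and rescale the box to unit size. We obtain a random line, which $\B(z,\by)$ records at scale $\Delta=\de^h$, and a random point on it, which we denote at that scale by $P'$. Note that $(P',C)\preceq C'$. The line has conditional entropy $bh+o(h)$, so
\begin{equation}\label{eqn:planarUpper}
I(P';\B(z,\by)\mid C)\leq(b-\sigma)h+o(h).
\end{equation}
In particular $0<\sigma\le b\le2$.

For $0\leq\tau\leq h$, the line at scale $\de^\tau$ has entropy $b\tau+o(h)$ given $C$. The time at scale $\de^\tau$ has entropy at least $a\tau-o(h)$ given the line. Clean these variables for a fine finite set of $\tau$. For each value of $C$, the lines then form a $(\Delta,b,\Delta^{-\eta})$-set, and the points on each line form a $(\Delta,a,\Delta^{-\eta})$-set of cardinality $\de^{-H(P'\mid\B(z,\by))+o(1)}$. Here $\eta\to0$ with $h$. Point-line duality and Theorem \ref{thm:RW} give
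\[ I(P';\B(z,\by)\mid C)\geq h\min\{b,(a+b)/2,1\}-o(h). \]
By \eqref{eqn:planarUpper} the minimum is not $b$, and if it is $(a+b)/2$ then $b\geq a+2\sigma$. So the minimum is at least $\min(1,a+\sigma)$.

On the other hand, the chain rule bounds this mutual information by $\phi_i^h(z,\by)+\iota_h$, where
\[ \iota_h=H([\Xi]_{\by-z}\mid C)-H([\Xi]_{\by-z}\mid C'). \]
For fixed $\by-z$, the first entropy is a nonincreasing function of $z$ with values in $[0,h]$, and the second is its value at $z+h$. Hence $\int\iota_h\,dz\leq h^2$. Summing $\iota_h/h$ over powers of $2$ shows that $\iota_h=o(h)$ almost everywhere.
\end{proof}

\subsection{An addition lemma}
Mann's theorem \cite{Mann} states the following. Let $A$ and $A'$ be sets of nonnegative integers containing $0$, and let $0<g\leq1$. If $\#(A\cap[1,x])+\#(A'\cap[1,x])\geq gx$ for $x=1,\dots,N$, then $\#((A+A')\cap[1,N])\geq gN$. We need a version for functions; a similar one is used in \cite{ZZ}. For measurable $a,\sigma$ with values in $[0,1]$, put
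\[ (a\oplus\sigma)(y)=\operatorname*{ess\,sup}_{0<z<y}\ \min\big(1,a(z)+\sigma(y-z)\big)\,1_{\{a(z)\sigma(y-z)>0\}}. \]

\begin{lemma}\label{lem:Mann}
Let $0<\eta<s<1$ and $0\le y\leq1$. Suppose that for all $z,v\in[0,y]$,
\[ \int_0^za\geq sz-\eta^2,\qquad\int_v^y\sigma\leq(1-s)(y-v)+\eta. \]
Let $v_0=\min(\{y\}\cup\operatorname{supp}\sigma)$. Then $\int_{v_0}^ya\oplus\sigma\geq\int_0^y\sigma+s(y-v_0)-O(\eta)$.
\end{lemma}
\begin{proof}
Extend $a$ by $1$ beyond $y$. A minimizer $z_0$ of $\int_0^za-(s-\eta)z$ satisfies $z_0\leq\eta$. Replacing $a$ by $a(z_0+\cdot)$ and $s$ by $s-\eta$, we may assume that $\int_0^za\geq sz$ for all $z$. We claim that if $v\in\operatorname{supp}\sigma$, $0\leq b\leq1-s$, and $\int_v^{v+z}\sigma\geq bz$ for $0\leq z\leq\ell$, then
\begin{equation}\label{eqn:MannClaim}
\int_v^{v+\ell}a\oplus\sigma\geq(s+b)\ell.
\end{equation}
For almost every $v'$ with $\sigma(v')>0$ we have $(a\oplus\sigma)(v'+\cdot)\geq a$ almost everywhere. Letting $v'\to v$ proves the case $b=0$.

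Let $b>0$, and normalize $v=0$, $\ell=1$. Fix a small $c>0$ and divide $[0,1]$ into equal intervals $I_0,\dots,I_{N-1}$. Let $a_p$ be the largest multiple of $1/N$ such that $a\geq a_p$ on all but a fraction $c$ of $I_p$, and define $\sigma_p$ likewise. These step functions converge to $a$ and $\sigma$ in $L^1$. Let $\xi_l$ be the maximum of $\min(1,a_p+\sigma_q)$ over $p+q\in\{l-1,l\}$ with $a_p\sigma_q>0$, or $0$ if there is no such pair. Then $a\oplus\sigma\geq\xi_l$ on all but a fraction $2c$ of $I_l$.

Let $A$ be the set of integers in $\bigcup_{a_p>0}[pN,(p+a_p)N]$, and define $A'$ from $\sigma$ in the same way. Then $A+A'+\{0,-1,-2\}$ has at most $N\sum_l\xi_l+O(N)$ elements in $[0,N^2]$. The last minimizer $x_0$ of $\#(A\cap[0,x])-(s-c)x$ on $\{0,\dots,N^2\}$ is $o(N^2)$, and $x_0+1\in A$. Translate $x_0$ to $0$, adjoin $0$, and delete the negative elements. Do the same for $A'$ with $b-c$. Mann's theorem gives $\sum_l\xi_l\geq(s+b-2c-o(1))N$. Letting $N\to\infty$ and then $c\to0$ proves \eqref{eqn:MannClaim}.

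Now put $b_j=j(1-s)/N$. For $1\leq j\leq N$, let $v_j$ be the last minimizer of $\int_0^v\sigma-b_jv$ on $[v_0,y]$, and let $v_{N+1}=y$. The claim applies on each nontrivial interval $[v_j,v_{j+1}]$, $0\le j\le N$, with $b=b_j$. For $j<N$, the average of $\sigma$ on this interval is at most $b_{j+1}$. For $j=N$, its integral is at most $b_N(y-v_N)+\eta$. Sum over $j$ and let $N\to\infty$.
\end{proof}

\section{An incidence estimate}\label{sec:incidence}
Let $\om>0$ be small, with $1/\om$ an integer. Divide the velocity scales $[0,1]$ into \emph{windows} $[v_w,v_{w+1}]$, where $v_w=w\om$, and put $C_w=\B(1-v_w,1)$. For a subspace $U\subset\R^n$ and a refinement $\Q$, define
\[ \mathfrak h_w(U,\Q)=\inf\sum_lH_\Q\big([\pi_{U^\perp}\Xi]_{b_{l+1}}\bigm|[\Xi]_{b_l},C_w\big), \]
where the infimum is over finite partitions $\{b_l\}$ of the window. This measures the branching of the velocity transverse to $U$.

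\begin{theorem}\label{thm:incidence}
Let $0<s<1$, $1\leq k\leq n$ and $c>0$. Let $(P,\Xi)$ be uniform for the trivial splitting, and suppose that $H([t]_z\mid L)\geq sz$ for $0\leq z\leq1$. Then there are $y\in[0,1]$, subspaces $U_w$ with $\dim U_w$ nondecreasing in $w$, and refinements $\Q_w$ of cost at most $c$, such that
\begin{multline*}
\sum_w\big(\mathfrak h_w(U_w,\Q_w)+(1-s)\om\dim U_w\big)\\
\leq I(P;L)-H([P]_y)+y-ks(1-y)+(k-1)(1-s)y+O(\sqrt\om).
\end{multline*}
The implicit constant depends only on $n$ and $s$.
\end{theorem}

\subsection{A high-low lemma}
\begin{lemma}\label{lem:highlow}
Let a system be uniform for a splitting with $u=\dim U\geq1$. Let $0<\by<\bar y\leq1$, and suppose that
\[ \partial_U\X(\by)<u,\qquad H([t]_z\mid\B(0,\bar y))\geq sz-\eta\quad(0\leq z\leq1). \]
Let $\eta'>0$. Then there are $\rho\in(0,\eta')$, a unit vector $\zeta\in U$, a closure of the cleaned system at resolution $\by$ with mesh less than $\eta'$, and a refinement $\Q$ of this closure of cost less than $\eta'$, such that
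\begin{enumerate}[label=(\alph*)]
\item $I_\Q(\B(0,\by);\B(1,\by))\leq\X(\by)+\eta'$;
\item $H_\Q([t]_z\mid\B(0,\by))\geq sz-\eta-\eta'$ for $0\leq z\leq1$;
\item whenever $j\rho\leq y_U$,
\[ \sum_{0\le i<j}H_\Q\big([\zeta\cdot\Xi]_{y_U-i\rho}\bigm|\B((i+1)\rho,\by)\big)\leq(1-s)j\rho+\eta+\eta'. \]
\end{enumerate}
These conclusions persist under further refinements of cost $0$.
\end{lemma}
\begin{proof}
Choose a large integer $q$, then a small $\kappa$, and then a small $\rho_0=1/\ell$. Put $\rho=q\rho_0$, $\by'=\by+\kappa\one_U$ and $\pi=\{j\rho_0\}$. We can arrange that $\by'+2\rho<\bar y$, that $\X_\pi(\by)\leq\X(\by)+\kappa$, and that
\begin{equation}\label{eqn:unsaturated}
\X_\pi(\by')-\X_\pi(\by)<u(\kappa-\rho).
\end{equation}
Let $\B_j=\B(j\rho_0,\by)$, except that we adjoin $[\Xi]_{\by'}$ to $\B_0$. This raises $\X_\pi(\by)$ by an amount in $[0,u\kappa]$. Let $\B_j'=\B(j\rho_0,\by')$. Clean the variables $\B_j$ and $(\B_j,\B_{j+1})$, and let $\M$ and $\M'$ be the closures of the two chains. Put
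\begin{equation}\label{eqn:G}
G(j\rho_0)=\sum_{i<j}H(\B_{i+1}\mid\B_i)\geq H([t]_{j\rho_0}\mid\B_0)\geq sj\rho_0-\eta.
\end{equation}
The increments of $G$ lie in $[0,\rho_0]$. By the cleaning, for grid points $z<z'$,
\begin{equation}\label{eqn:timeProb}
\M\big([t]_{z'}\bigm|\text{all states up to }z\big)\leq\de^{G(z')-G(z)-o(1)}.
\end{equation}

\emph{Step 1: a high frequency.} Let $x$ and $x'$ be the vectors $\de^{-y_U}\pi_UX_1$ and $\de^{-y_U}\pi_UX_0$, rounded to the group $\mathcal Z=(\de^\kappa\Z/\Z)^u$. They are functions of $\B_\ell'$ and $\B_0'$. Let $p$ be the conditional law of $x$ given $\B_\ell$, and $p'$ that of $x'$ given $\B_0$. Along every path of $\M'$,
\[ x'=x-\Delta+O(\de^\kappa),\qquad\Delta=\de^{-y_U}t\,\pi_U\Xi, \]
where $t$ is read from $\B_\ell$ and $\Xi$ from $\B_0$. Let $\psi\geq0$ be a constant multiple of a Fej\'er kernel with frequencies $|\nu|<\de^{-\kappa}/2$, such that $\psi\geq\de^{-u\kappa}$ on the range of this error. Define a function of the coarse path and of $x\in\mathcal Z$ by
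\[ \varphi=(p*\psi)(x)\,(p'*\psi)(x-\Delta). \]

Let $\mu$ be the product of $\M$ and the uniform measure on $\mathcal Z$, and let $\mu'$ be the law of the coarse path and $x$ under $\M'$. These data determine the fine path, and the coarse consecutive pairs have the same laws under $\M$ and $\M'$. So the normalized relative entropy of $\mu'$ with respect to $\mu$ is $H(\M)+u\kappa-H(\M')$. The normalized $\mu'$-expectation of $\log\varphi$ is at least $2u\kappa-H(\B_\ell'\mid\B_\ell)-H(\B_0'\mid\B_0)$. By Jensen's inequality, $\log\E_\mu\varphi$ is at least this expectation minus the relative entropy. Using \eqref{eqn:closure} and \eqref{eqn:unsaturated}, we get
\[ \liminf\frac{\log\E_\mu\varphi}{\log(1/\de)}\geq u\kappa-\X_\pi(\by')+\X_\pi(\by)>u\rho. \]

Averaging first in $x$ gives
\[ \E_\mu\varphi=\sum_{|\nu|<\de^{-\kappa}/2}\E_\M\big[\widehat{p*\psi}(\nu)\,\overline{\widehat{p'*\psi}(\nu)}\,e(\nu\cdot\Delta)\big], \]
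and every term is $O(1)$. The terms with $|\nu|\leq\de^{-\rho}$ cannot account for the sum. Hence there is $\nu=\de^{-l}\zeta$, with $|\zeta|=1$ and $\rho\leq l\leq\kappa$, such that
\begin{equation}\label{eqn:high}
\big|\E_\M[g(\B_0)\,g'(\B_\ell)\,e(t\Theta)]\big|\gtrsim\de^{u\kappa},\qquad\Theta=\de^{-l-y_U}\zeta\cdot\Xi,
\end{equation}
for some functions with $|g|,|g'|\leq1$. Along a subsequence, fix a grid point $l_0$ with $l\leq l_0\leq l+\rho_0$.

\emph{Step 2: orthogonality.} Consider the Markov chain $A_i=\B_{iq}$ for $0\leq i\leq i_*=\lfloor y_U/\rho\rfloor$. Let $\Theta_i$ be the value of $\Theta$ read from $A_i$, so that $\Theta_0=\Theta$ and $|\Theta-\Theta_i|\les\de^{-l-i\rho}$. Put
\[ a_i=G(l_0+(i+1)\rho)-G(l_0+i\rho),\qquad\varepsilon_i=\de^{\rho-a_i+2\rho_0}. \]
Partition $\R$ into intervals of length $\de^{-l-i\rho}$. Call step $i<i_*$ of a path \emph{light} if the interval containing $\Theta_i$ has conditional probability at most $\varepsilon_i$ given $A_{i+1}$, and \emph{heavy} otherwise.

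Fix a pattern of light and heavy steps, and let $\chi_i(A_i,A_{i+1})$ indicate that step $i$ has the prescribed type. For $\tau\in\R$, define
\[ g_i(\tau)=\E\Big[g\prod_{j<i}\chi_j\;e(\tau(\Theta-\Theta_i))\Bigm|A_i\Big]. \]
This function has frequencies $O(\de^{-l-i\rho})$, and the Markov property gives
\[ g_{i+1}(\tau)=\E\big[\chi_i\,e(\tau(\Theta_i-\Theta_{i+1}))\,g_i(\tau)\bigm|A_{i+1}\big]. \]
Let $W_i$ be the $L^1$-normalized dilate of $(1+|\tau|)^{-2}$ to scale $\de^{l+i\rho}$, and put $E_i=\E[(|g_i|^2*W_i)(t)]$. Local constancy gives $|g_i|^2+|g_i|^2*W_{i+1}\les|g_i|^2*W_i$. Since $t$ and $A_i$ are independent given $A_{i+1}$, Cauchy--Schwarz gives $E_{i+1}\les E_i$ at every step.

At a light step, group the terms of $g_{i+1}$ by the interval containing $\Theta_i$. Local orthogonality between groups, and Cauchy--Schwarz within each group, give
\[ |g_{i+1}|^2*W_i\les\varepsilon_i\,\E\big[|g_i|^2*W_i\bigm|A_{i+1}\big]. \]
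Now condition on $A_{i+1}$ and $[t]_{l_0+i\rho}$. Since $l_0\geq\rho$, \eqref{eqn:timeProb} shows that each value of $[t]_{l_0+(i+1)\rho}$ has probability at most $\de^{a_i-o(1)}$. The function $|g_{i+1}|^2*W_{i+1}$ is essentially constant on these intervals. Comparing the sum over them with an integral, we obtain
\[ E_{i+1}\leq\de^{a_i-\rho-\rho_0-o(1)}\,\E[(|g_{i+1}|^2*W_i)(t)]\leq\de^{\rho_0-o(1)}E_i. \]

The contribution of the pattern to \eqref{eqn:high} is $\E[g_{i_*}(t)e(t\Theta_{i_*})g']$, which is $O(E_{i_*}^{1/2})$. If the pattern has at least $3u\kappa/\rho_0$ light steps, this is at most $\de^{3u\kappa/2-o(1)}$. The number of patterns is bounded, so some pattern with fewer light steps has probability $\gtrsim\de^{u\kappa}$. Let $\Q$ be $\M$ conditioned on this pattern.

\emph{Step 3: the conclusions.} The cost of $\Q$ is at most $u\kappa$, and the paths and states of $\M$ are uniform. So (a) follows from \eqref{eqn:closure}, and (b) from \eqref{eqn:G} and \eqref{eqn:timeProb}. A heavy step allows at most $1/\varepsilon_i$ intervals for each value of $A_{i+1}$, and a light step contributes at most $\rho$ to (c). Hence the sum in (c) is at most
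\[ j\rho-G(l_0+j\rho)+G(l_0)+\frac2q+3uq\kappa\leq(1-s)j\rho+\eta+l_0+\frac2q+3uq\kappa. \]
This proves (c) for suitable $q$ and $\kappa$. Only the support and the cost of $\Q$ were used, which gives the last assertion.
\end{proof}

\subsection{Choosing the coordinates}
We begin the proof of Theorem \ref{thm:incidence}. The construction has at most $n+1$ stages. We call an error \emph{negligible} if it can be made arbitrarily small in terms of $\om$ and $c$. At stage $r$ we have the following data.
\begin{itemize}
\item A level $y_r\in[0,1]$ and a splitting $\zeta_1,\dots,\zeta_r,U$.
\item A uniform system $(X,t,\Xi)$ such that $H([t]_z\mid\B(0,y_r))\geq sz$, up to a negligible error.
\item For each $w$ with $v_w\leq y_r$, a \emph{mark} $(X^w,t^w,\Xi^w)$ on the same probability space. Its law is a refinement of the original system of negligible cost, and
\begin{equation}\label{eqn:mark}
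|t-t^w|\les\de^{y_r-v_w},\quad|\Xi-\Xi^w|\les\de^{v_{w+1}},\quad|X-X^w-(t-t^w)\Xi|\les\de^{y_r}.
\end{equation}
\end{itemize}
The marks retain the fine information that a closure forgets. From now on $C_w$ is computed from the mark, and we require the variables $([\Xi^w]_\bv,C_w)$ to be uniform. Put $F_w(\bv)=H([\Xi^w]_\bv\mid C_w)$. By \eqref{eqn:mark}, $C_w$ determines $\B(y_r-v_w,y_r)$. Hence, for $\bv\leq\bv'\leq v_{w+1}$,
\begin{equation}\label{eqn:markEntropy}
F_w(\bv')-F_w(\bv)\leq H\big([\Xi]_{\bv'}\bigm|[\Xi]_\bv,\B(y_r-v_w,y_r)\big).
\end{equation}
At stage $0$ we take $y_0=1$ and $U=\R^n$, and all marks equal the original system.

At each stage we also choose a negligible offset $\be$, with $0<e_1<\dots<e_r<e_U$. By Fubini's theorem, for almost every $\be$ the functions $\X$ and $F_w$ are differentiable at $y-\be$ for almost every $y$, and Lemma \ref{lem:planar} holds at $(z,y-\be)$ for almost every $(z,y)$. We choose such an offset. For $r\geq1$ we take it arbitrarily close to the preceding offset with its last entry repeated.

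\subsubsection{The contribution of the newest coordinate}
Let $r\geq1$. On $[0,y_r]$ define
\[ a(z)=\frac{d}{dz}H([t]_z\mid\B(0,y_r)),\qquad\sigma_r(v)=\partial_rF_w(v-\be)\quad(v_w<v<v_{w+1}), \]
and put $\xi_r=a\oplus\sigma_r$. These functions take values in $[0,1]$.

Let $y<y_r$, $\by=y-\be$ and $v_w<y-z<v_{w+1}$. For small $h$, in the notation of Lemma \ref{lem:planar},
\[ \B(z,\by)\preceq([t]_z,\B(0,y_r)),\qquad C'\preceq\big([\Xi]_{\by-z-h\one_r},\B(y_r-v_w,y_r)\big). \]
By \eqref{eqn:markEntropy}, the lemma applies almost everywhere with $a(z)$ and $\sigma_r(y-z)$, when these are positive. So for almost every $y<y_r$,
\[ \liminf_{h=2^{-l}\to0}h^{-1}\sup_{z\le y}\phi_r^h(z,y-\be)\geq\xi_r(y). \]

Fix $h\le\om^3$ so small that the positive part of $\xi_r-h^{-1}\sup_z\phi_r^h$ has integral less than $\om^3$. We also require the difference quotients of the $F_w$ in direction $\one_r$, with step $h$, to be within $\om^3$ of $\sigma_r$ in $L^1$. Averaging Lemma \ref{lem:X}(ii) and \eqref{eqn:submodular}, we obtain
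\begin{equation}\label{eqn:persist}
\int_I\partial_r\X(y-\be)\,dy\geq\int_I\xi_r-\om,\qquad\int_{v_w}^{v_{w+1}}\partial_rF_w(v-\be)\,dv\leq\int_{v_w}^{v_{w+1}}\sigma_r+\om^2
\end{equation}
for all intervals $I$ and all windows below the current level.

This deduction uses only the values of $\phi_r^h$ and $F_w$, at the fixed step $h$. The later stages change these values by arbitrarily small amounts, as we check next. Therefore \eqref{eqn:persist} remains true at all later stages, with the same functions $\xi_r$ and $\sigma_r$.

\subsubsection{The next stage}
Call $y\in(2\om,y_r)$ \emph{regular} if $\X$ is differentiable at $y-\be$ and
\begin{equation}\label{eqn:regular}
\X(y-\be)-\X(y-2\om-\be)\leq\sqrt\om.
\end{equation}
Since $\X$ is monotone and bounded, the other points of $[0,y_r]$ have measure $O(\sqrt\om)$. If $\partial_U\X(y-\be)\geq\dim U$ at every regular $y$, we stop and put $y_{r+1}=\dots=y_{n+1}=0$. This happens at the latest when $r=n$.

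Otherwise, choose a regular $y^*$ with $\partial_U\X(y^*-\be)<\dim U$, within $\om$ of the supremum of such points. Apply Lemma \ref{lem:highlow} at $\by=y^*-\be$, with $\bar y=y_r$ and with $\eta'$ as small as we please. It provides the next system. Put $\zeta_{r+1}=\zeta$ and $y_{r+1}=y^*-2\om$.

To define the new marks, choose for each $w$ a grid point $z_j\in[y_{r+1}-v_w,y_{r+1}-v_w+\eta']$. Under the closure, sample the mark from its old conditional law given the state $\B_j$. The mark then has its old law, and \eqref{eqn:mark} holds at level $y_{r+1}$ because $\by-z_j\geq v_{w+1}$. Now pass to $\Q$, and make the system and the marks uniform for the new splitting. The required bound for the times is Lemma \ref{lem:highlow}(b).

By \eqref{eqn:order}, each box $\B(z,y_{r+1}+\om)$ is determined by one state of the closure. So a previously uniform variable which is determined by such a box, or by a mark, changes its entropy by at most $\eta'$. Changing the offset has an arbitrarily small effect as well. This justifies the persistence of \eqref{eqn:persist}. It also shows that $H([P]_y)$ changes negligibly for $y\leq y_{r+1}$.

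\subsubsection{The new coordinate carries little entropy}
We claim that
\begin{equation}\label{eqn:tail}
\int_v^{y_{r+1}}\sigma_{r+1}\leq(1-s)(y_{r+1}-v)+O(\sqrt\om)\qquad(0\leq v\leq y_{r+1}).
\end{equation}
In the new system let $P^*=\B(1,\by)$ and $C_w^*=\B(y_{r+1}-v_w,y_{r+1})$. Let $\pi$ consist of $0$, $1$ and the points $y_{r+1}-v_w\geq0$. The chain rule gives
\begin{align*}
\sum_wH([\Xi]_{v_{w+1}}\mid C_w^*)&=H(\B(0,\by))-\X_\pi(y_{r+1})+O(\om),\\
\sum_wH([\Xi]_{v_{w+1}}\mid C_w^*,P^*)&=H(\B(0,\by))-I(\B(0,\by);P^*)+O(\om).
\end{align*}
Each pair $(C_w^*,C_{w+1}^*)$ is determined by a box $\B(z,y_{r+1}+\om)$. Thus $\X_\pi(y_{r+1})$ differs negligibly from its value in the old system, which is at least the old $\X(y_{r+1}-\be)$. Subtracting the two identities, and using Lemma \ref{lem:highlow}(a) and \eqref{eqn:regular}, we find
\begin{equation}\label{eqn:strip}
\sum_wI([\Xi]_{v_{w+1}};P^*\mid C_w^*)=O(\sqrt\om).
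\end{equation}

Consider a step $[y^*-(i+1)\rho,y^*-i\rho]$ lying in the window $w$, at distance at least $e_U$ from its endpoints. The other steps have negligible total length. By \eqref{eqn:submodular} and \eqref{eqn:markEntropy}, the integral of $\sigma_{r+1}$ over this step is at most
\[ H\big([\zeta\cdot\Xi]_{y_U-i\rho}\bigm|[\Xi]_{\by-(i+1)\rho},C_w^*\big), \]
up to an error which tends to $0$ with the change of offset. Since $P^*$ and $[\Xi]_{\by-(i+1)\rho}$ determine $\B((i+1)\rho,\by)$, this is at most the $i$th term of Lemma \ref{lem:highlow}(c) plus
\[ I\big([\Xi]_{\by-i\rho};P^*\bigm|[\Xi]_{\by-(i+1)\rho},C_w^*\big). \]
By the chain rule and \eqref{eqn:strip}, these additional terms have sum $O(\sqrt\om)$. This proves \eqref{eqn:tail}.

\subsection{Proof of Theorem \ref{thm:incidence}}
Extend each $\xi_i$, $1\le i\le n$, by setting $\xi_i=1$ on $[y_i,1]$. At stage $r$ we have $\partial_U\X\geq n-r$ on $[y_{r+1},y_r]$, outside a set of measure $O(\sqrt\om)$. Together with \eqref{eqn:persist} and monotonicity, this gives
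\[ \X(y_r-\be)\geq\X(y-\be)+\sum_{i=1}^n\int_y^{y_r}\xi_i-O(\sqrt\om)\qquad(y_{r+1}\leq y\leq y_r). \]
By Lemmas \ref{lem:X}(i) and \ref{lem:highlow}(a), the left side at stage $r+1$ is at most $\X(y^*-\be)+\om$ at stage $r$. Chaining these inequalities and using Lemma \ref{lem:X}(i) at both ends, we obtain for the original system
\begin{equation}\label{eqn:total}
I(P;L)-H([P]_y)+y\geq\sum_{i=1}^n\int_y^1\xi_i-O(\sqrt\om)\qquad(0\leq y\leq1).
\end{equation}

Put $D_i=\int_0^{y_i}\sigma_i+(1-s)(1-y_i)$ and $b_i=\min(\{y_i\}\cup\operatorname{supp}\sigma_i)$. By \eqref{eqn:tail} and Lemma \ref{lem:Mann},
\[ \int_{b_i}^1\xi_i\geq D_i+s(1-b_i)-O(\sqrt\om). \]
Let $y$ be the $k$th smallest of the $b_i$. For the indices of the $k$ smallest, the bound $\xi_i\leq1$ gives $\int_y^1\xi_i\geq D_i+s(1-y)-(1-s)(y-b_i)-O(\sqrt\om)$. One of them has $b_i=y$. For the other indices, $\int_y^1\xi_i\geq D_i-O(\sqrt\om)$. Hence
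\begin{equation}\label{eqn:sumXi}
\sum_i\int_y^1\xi_i\geq\sum_iD_i+ks(1-y)-(k-1)(1-s)y-O(\sqrt\om).
\end{equation}

Given $w$, choose $r$ with $y_{r+1}<v_{w+1}\leq y_r$. Let $U_w$ be the subspace and $\Q_w$ the law of the mark at stage $r$. Then $\dim U_w$ is nondecreasing, and $\om\sum_w\dim U_w\leq\sum_i(1-y_i)+n\om$. If $r=0$, then $\mathfrak h_w=0$. Otherwise, divide the window into steps of length $h\leq e_U-e_r$. By \eqref{eqn:submodular}, the integral of $\partial_UF_w$ over a step is at most
\[ H_{\Q_w}\big([\Xi]_{v+h}\bigm|[\Xi]_v,[\pi_{U_w^\perp}\Xi]_{v+h},C_w\big), \]
where $[v,v+h]$ is the step shifted by $-e_U$. Subtract the sum of these terms from the total increment of $F_w$. By \eqref{eqn:persist},
\[ \mathfrak h_w(U_w,\Q_w)\leq\sum_{i\leq r}\int_{v_w}^{v_{w+1}}\partial_iF_w(v-\be)\,dv+O(e_U)\leq\sum_{i\leq r}\int_{v_w}^{v_{w+1}}\sigma_i+O(\om^2). \]
So the left side in Theorem \ref{thm:incidence} is at most $\sum_iD_i+O(\om)$. The theorem follows from \eqref{eqn:total} and \eqref{eqn:sumXi}. \qed

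\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
The case $\alpha=d$ is trivial, and the case $\alpha=n/2$ follows by letting $\alpha$ decrease. So assume that $s=s(d,\alpha)\in(0,1)$. After a finite decomposition and an affine change of variables, $S$ is the graph of a $C^{2,\vartheta}$ function $\Phi$ on $[0,1]^n$ with $\nabla^2\Phi$ comparable to the identity.

Suppose that the theorem fails. Then there are $\eps>0$ and a sequence $R\to\infty$ for which
\begin{equation}\label{eqn:contrary}
\|f\|_{L^2}=1,\qquad R\|f\|_{L^2(Y)}^2\geq\gamma R^{s+\eps},\qquad\gamma=\gamma_{\alpha,R}(Y)\geq1.
\end{equation}
Fix $\eta$ and $\om$ small in terms of $\eps$. Let $J$ be an integer, large in terms of $\eta$, and let $K$ be the largest power of $2$ with $K^{2J}\leq R$. In this section $A\less B$ means that $A\leq K^{C/J}B$ for large $R$, with $C$ independent of $J$, and $\approx$ denotes the two-sided relation. We omit Schwartz tails, which are smaller than every power of $R$.

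For a dyadic cube $\tau\subset[0,1]^n$ of side $K^{-j}$, let $f_\tau$ be the Fourier restriction of $f$ to $\tau\times\R$. The \emph{velocity} of $\tau$ is the value of $-\nabla\Phi$ at its center. Let $\tau^*$ be the box through the origin with this velocity, of width $K^j$ and length $K^{2j}$.

A \emph{layer} of level $j$ and amplitude $a$ is a finite set of points $p$, each labeled by a cube $\tau$ of side $K^{-j}$, with $|f_\tau(p)|\geq a$. We require that every translate of $\tau^*$ contain $\less1$ points with label $\tau$. All our layers have at most $R^C$ points and amplitude at least $R^{-C}$.

\subsection{One step of the wave packet decomposition}
For each cube $\tau'$ of side $K^{-j-1}$, tile $\R^d$ by translates $T$ of $(\tau')^*$. Choose real Schwartz functions $\psi_T$, adapted to $T$ and with Fourier support in the dual box, such that $\sum_T\psi_T^2=1$. Put $f_T=\psi_T^2f_{\tau'}$ and $a_T=\sup|\psi_Tf_{\tau'}|$. A point $p$ with label $\tau$ is \emph{incident} to $T$ if $\tau'\subset\tau$ and $p\in K^{1/J}T$.

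For each $\tau$, also tile $\R^d$ by translates of $K^2\tau^*$, called \emph{blocks}. Assign each $T$ with $\tau'\subset\tau$ to the block containing its center. For a subspace $U\subset\R^n$, a \emph{$U$-slab} is the preimage under $\pi_{U^\perp}$ of a cube of side $K^{-j-1}$. A set of tubes is \emph{$(u,Z)$-thin} if, in each block, their velocities lie in at most $Z$ slabs parallel to one $u$-dimensional subspace. The subspace may depend on the block.

\begin{lemma}\label{lem:step}
Let $\A$ be a layer of level $j$, with $N$ points and amplitude $a$. There are a subset $\A'\subset\A$ with $\#\A'\geq(\log R)^{-C_J}N$, a set $\T'$ of tubes with $a_T\sim a'\gtrsim K^{-n}a$, and numbers $M,\la,N'\geq1$ with the following properties. Put
\[ \mu=\frac{a^2}{Ma'^2},\qquad\Gamma=\frac{\la\mu}{K^n},\qquad Z_u=K^{-10n\eta}\mu\Big(\frac{\Gamma}{K^2}\Big)^{u/2}. \]
\begin{enumerate}[label=(\roman*)]
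\item We have $\#\T'\leq N'$ and $NM\approx N'\la$. Each point of $\A'$ is incident to $\approx M$ tubes of $\T'$, and each tube of $\T'$ to at most $\la$ points of $\A'$.
\item In any time interval of length $K^{2j}$, a tube of $\T'$ is incident to $\less\la/\Gamma$ points of $\A'$. Also $\Gamma\less K^2$ and $\mu\less K^n$.
\item If $j\geq1/\vartheta$ and $0\leq u\leq n$, every $(u,Z_u)$-thin subset of $\T'$ has at most $K^{-\eta}N'$ elements.
\end{enumerate}
\end{lemma}
\begin{proof}
For a set of tubes $\T$ and a point $p$ with label $\tau$, let $f_\T(p)$ be the sum of $f_T(p)$ over the $T\in\T$ with $\tau'\subset\tau$. A \emph{configuration of order $i$} is a pair $(\A_1,\T)$, with $\A_1\subset\A$, such that
\[ \#\A_1\geq(\log R)^{-2i}N,\qquad|f_\T|\geq(\log R)^{-2i}a\ \text{ on }\A_1. \]
The tubes with $a_T\ll K^{-n}a$ contribute at most $a/2$ at each point. So dyadic pigeonholing gives a configuration of order $1$, with at most $R^C$ tubes, in which $a_T\sim a'$.

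Attach to a configuration the numbers $N'=\#\T$, the largest number $M$ of tubes incident to a point, and the largest number $\la$ of points incident to a tube. Pass to a subconfiguration of the next order whenever this reduces one of them by a factor $K^{1/J}$. The process stops at a configuration $(\A_1,\T)$ of order $O(J^2)$, and we fix its parameters.

At least half of the points of $\A_1$ are incident to $\gtrapprox M$ tubes, since otherwise we could reduce $M$. Thus $NM\less N'\la$. Next divide $\T$ into the tubes incident to more than $K^{-1/J}\la$ points and the rest. One class carries half the amplitude on half the points. It is not the second class, which would reduce $\la$. So the first class has $\gtrapprox N'$ members, and $N'\la\less NM$. Also $a\less Ma'$, whence $\mu\less M\less K^n$.

Fix $\tau$ and rescale $\tau^*$ to the unit cube. The tubes become $K\times\dots\times K\times K^2$ tubes. Suppose that the frequency cubes of a set of tubes are divided among boundedly overlapping slabs $\Sigma$ of thickness $O(K^{-1})$, parallel to a $u$-dimensional subspace $U'$. Let $f_\Sigma$ be the corresponding sums, and put $V^2=\sum_\Sigma|f_\Sigma|^2$. Tile $\R^d$ by plates $D$ of size $1$ along $U'$ and in time, and of size $K$ along $U'^\perp$. Let $D^+=K^{1/(2J)}D$. Local orthogonality, and the local constancy of $|f_\Sigma|$ on plates, give
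\begin{equation}\label{eqn:plate}
\sum_{p\in\A_1\cap D}\Big|\sum_\Sigma f_\Sigma(p)\Big|^2\less\int_{D^+}V^2,\qquad\sup_DV^2\less\frac1{|D|}\int_{D^+}V^2.
\end{equation}
If $D$ contains a point of $\A_1$, at most $M$ tubes are non-negligible on the $K$-cubes meeting $D^+$.

Take $u=0$ and all the tubes of $\T$ belonging to $\tau$. Then \eqref{eqn:plate} shows that a plate contains $\less K^nMa'^2/a^2=\la/\Gamma$ points of $\A_1$. In a unit time interval, the points incident to a tube lie in $\less1$ plates. Summing over time intervals gives $\Gamma\less K^2$, and (ii) follows.

Now let $j\geq1/\vartheta$, and let $\mathcal C\subset\T$ be $(u,Z_u)$-thin. We claim that
\begin{equation}\label{eqn:thin}
\#\{p\in\A_1:|f_{\mathcal C}(p)|\geq b\}\leq K^{-2\eta}N,\qquad b=K^{-2\eta}a.
\end{equation}
If $u=0$, then $|f_{\mathcal C}(p)|^2\less Z_0Ma'^2=K^{-10n\eta}a^2$, and the set is empty.

Let $u\geq1$. A point is incident to tubes from $\less1$ blocks, so we may treat one block at a time, with a threshold $\approx b$. After rescaling, the map from frequency to velocity is affine up to an error $O(K^{-j\vartheta})=O(K^{-1})$. Hence the frequency cubes lie in $O(Z_u)$ parallel slabs $\Sigma$ as above, and each $f_\Sigma$ has $(K^{-1},u+1)$-concentrated frequencies at scale $K^2$.

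If $D$ contains a point counted in \eqref{eqn:thin}, then Cauchy--Schwarz and \eqref{eqn:plate} show that the average of $V^2$ on $D^+$ is $\gtrapprox b^2/Z_u$. By \eqref{eqn:plate} and H\"older's inequality, the number of such points in $D$ is
\[ \less b^{-2}(Z_u/b^2)^{2/u}\int_{D^+}V^{2+4/u}. \]
Let $\Omega$ be the union of the $K$-cubes meeting these $D^+$. For dyadic $M'$, let $\Omega_{\Sigma,M'}$ consist of the cubes of $\Omega$ on which the tubes of $\Sigma$ have multiplicity $\sim M'$. For each $M'$, a cube lies in $\les M/M'$ of these sets. H\"older's inequality and Theorem \ref{thm:dec}, with $m=u+1$, give
\[ \int_\Omega V^{2+4/u}\less\sum_{M'}\Big(\frac M{M'}\Big)^{2/u}\sum_\Sigma\int_{\Omega_{\Sigma,M'}}|f_\Sigma|^{2+4/u}\less M^{2/u}\sum_Ta'^{\,2+4/u}K^{n+2}. \]
Summing over the blocks and over $\tau$, the left side of \eqref{eqn:thin} is
\[ \less K^{12\eta}N\,\frac{K^2}{\Gamma}\Big(\frac{Z_u}{\mu}\Big)^{2/u}\leq K^{-8\eta}N. \]
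This proves the claim.

If $j\geq1/\vartheta$, remove from $\T$ thin subsets with more than $K^{-\eta}N'$ elements, for as long as possible. Let $\T'$ be what remains; it satisfies (iii). There are at most $K^\eta$ removals. By \eqref{eqn:thin}, they change $f_\T$ by at most $K^{-\eta}a$ outside a set of $K^{-\eta}N$ points. So $\T'$ carries half the amplitude on half of $\A_1$. Since $M$ cannot be reduced, at least half of these points are incident to $\gtrapprox M$ tubes of $\T'$. They form $\A'$.
\end{proof}

\subsection{A random path of wave packets}
By dyadic pigeonholing, we can choose points in $N_0$ different unit cubes of $Y$ which form a layer $\A_0$ of level $0$ and amplitude $a_0$, with $N_0a_0^2\gtrapprox\|f\|_{L^2(Y)}^2$. Let $p_0$ be uniformly distributed on $\A_0$.

Suppose that we have a random path $(p_0,\dots,p_j)$ whose last point is distributed on a layer $\A_j$, uniformly up to a factor $2$. Apply Lemma \ref{lem:step}, and add the index $j$ to its parameters. Condition on $p_j\in\A_j'$, and choose $T\in\T_j'$ uniformly among the tubes incident to $p_j$. By (i), each tube has probability $\less1/N_j'$. Condition further on a dyadic level set of this probability which has mass $\gtrsim1/\log R$. It consists of $N_{j+1}\approx N_j'$ tubes. For each of them fix a point $p_{j+1}\in K^{1/J}T$ with $|f_{\tau'}(p_{j+1})|\gtrsim a_j'$, and label it by $\tau_{j+1}=\tau'$. These points form the layer $\A_{j+1}$, of amplitude $a_{j+1}\sim a_j'$.

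After $J$ steps, all the conditioning has multiplied probabilities by at most $(\log R)^{C_J}$. So for $j\geq1/\vartheta$, the tube chosen at step $j$ lies in any given $(u,Z_{u,j})$-thin set with probability $\less K^{-\eta}$. Also $p_j-p_0\in K^{C/J}\tau_j^*$. Plancherel's theorem and local constancy give $N_Ja_J^2K^{J(n+2)}\less1$, while (i) gives
\[ \Gamma_j\approx\frac{N_ja_j^2}{K^nN_{j+1}a_{j+1}^2}. \]

We now let $J$ tend to infinity with $R$, sufficiently slowly. Then $K=R^{o(1)}$, and a product of $J$ factors $K^{C/J}$ is $R^{o(1)}$. By \eqref{eqn:contrary}, $\prod_{j<J}\Gamma_j\geq\gamma R^{s+\eps-o(1)}$. Choose $j_*\leq J$ to maximize $\prod_{j<j_*}K^{-2s}\Gamma_j$, and put $\de=K^{-j_*}$. Then
\begin{equation}\label{eqn:top}
\prod_{j<j_*}\Gamma_j\geq\gamma\de^{-2s}R^{\eps-o(1)},\qquad\prod_{j\leq i<j_*}\Gamma_i\geq K^{2s(j_*-j)}\quad(0\le j\leq j_*).
\end{equation}
Since $\Gamma_j\less K^2$, we have $\de^{-2}\geq R^{\eps-o(1)}$. So factors $R^{o(1)}$ are $\de^{-o(1)}$. From now on, sums and products over $j$ run over $j<j_*$. Logarithms are in base $1/\de$, and we pass to limits as in Section \ref{sec:entropy}.

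Let $Q$ be the lattice cube of side $\de^{-2}$ containing $p_0$. Let $P$ be the image of $p_0$ when $Q$ is rescaled to $[0,1)^d$, and let $\Xi$ be the velocity of $\tau_{j_*}$. We record two properties, each holding outside an event of probability $o(1)$.

\subsubsection{Points and times on a line}
A path $(p_0,\dots,p_{j_*})$ has probability at most $R^{o(1)}N_0^{-1}\prod M_j^{-1}=R^{o(1)}N_{j_*}^{-1}\prod\la_j^{-1}$. The pair $(Q,p_{j_*})$, including the label, takes at most $R^{o(1)}N_{j_*}$ values. Outside an event of probability $o(1)$, each path therefore has conditional probability at most $R^{o(1)}\prod\la_j^{-1}$ given this pair.

If the time of $p_0$ is known to within $K^{2j}$, then for $i\geq j$ the time of $p_i$ is known to within $K^{2i+C/J}$. Count the paths backwards from $p_{j_*}$, using Lemma \ref{lem:step}(i) and (ii). By \eqref{eqn:top}, each time interval of length $K^{2j}$ has conditional probability at most $R^{o(1)}K^{-2s(j_*-j)}$.

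\subsubsection{Slabs of velocities}
Call $j$ \emph{interior} to the window $w$ if
\[ j\geq1/\vartheta,\qquad v_w<1-2\om,\qquad\de^{v_{w+1}}\leq K^{-j-1}<K^{-j}\leq\de^{v_w}. \]
For such $j$ let $\mathcal F_j=(Q,C_w,\tau_j)$. After rescaling, a block at step $j$ has length at most $\de^{2-2v_{w+1}}$ and width at most $\de^{2-v_{w+1}-o(1)}$. These are smaller, by a power of $\de$, than the length $\de^{1-v_w}$ and the width $\de$ of $C_w$. So each block is compatible with only $O(1)$ values of $\mathcal F_j$.

For each value of $\mathcal F_j$ and each $u$, choose a $u$-dimensional subspace $U$ and at most $Z_{u,j}$ $U$-slabs so as to maximize the conditional probability that they contain the velocity of $\tau_{j+1}$. The tubes selected in this way lie in $O(1)$ thin sets. Hence the expectation of the maximum is $\less K^{-\eta}$. By Markov's inequality, outside an event of probability $o(1)$, all these maxima are at most $K^{-\eta/2}$.

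\subsection{Conclusion of the proof}
Choose a value of $Q$ for which the two exceptional events together have conditional probability at most $1/2$. Let $\PP$ be the law conditioned on this value. Remove the exceptional events, and make $(P,\Xi)$ uniform at cost $0$.

The pair $(Q,p_{j_*})$ determines $L$, and together with $P$ it determines the path. The pointwise probability bounds above therefore give
\begin{equation}\label{eqn:system}
H(P\mid L)\geq\sum_j\log\la_j,\qquad H([t]_z\mid L)\geq sz\quad(0\leq z\leq1).
\end{equation}
Apply Theorem \ref{thm:incidence} with $k=\lfloor\alpha\rfloor$ and $c=\eta^2\om$, and denote the left side of its conclusion by $\mathcal D$. We claim that
\begin{equation}\label{eqn:mu}
\sum_j\log\mu_j\leq\mathcal D+O(\eta+\om).
\end{equation}

Put $u_j=\dim U_w$ when $\de^{v_{w+1}}<K^{-j}\leq\de^{v_w}$, and put $Z_j=Z_{u_j,j}$. Then $Z_j\leq K^n$. Let $j$ be interior to $w$. In a fixed tiling by $U_w$-slabs, let $\Sigma_j$ be the slab containing the velocity of $\tau_{j+1}$. Call a slab \emph{popular} if its $\Q_w$-probability given $\mathcal F_j$ is at least $1/Z_j$, and let $q_j$ be the $\Q_w$-probability that $\Sigma_j$ is popular.

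There are at most $Z_j$ popular slabs, so their total $\PP$-probability given $\mathcal F_j$ is at most $K^{-\eta/2}$. Thus the conditional relative entropy of $\tau_{j+1}$ given $\mathcal F_j$, for $\Q_w$ with respect to $\PP$, is at least $\frac\eta2q_j\log K-\log2$. Within a window, $\mathcal F_{j+1}$ is obtained by adjoining $\tau_{j+1}$ to $\mathcal F_j$. By the chain rule, these relative entropies have sum at most $\eta^2\om+o(1)$. Hence $\sum_jq_j\log K\leq2\eta\om+o(1)$.

The $\Q_w$-entropy of $\Sigma_j$ given $\mathcal F_j$ is at least $(1-q_j)\log Z_j\geq\log Z_j-nq_j\log K$. On the other hand, $\tau_j$ determines the earlier slabs. So the chain rule, on each interval of a partition of the window, bounds the sum of these entropies by $\mathfrak h_w(U_w,\Q_w)$. The steps which are not interior contribute $O(\om)$ in total, and we obtain
\[ \sum_j\log Z_j\leq\sum_w\mathfrak h_w(U_w,\Q_w)+O(\eta+\om). \]
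Since $u_j$ is nondecreasing, summation by parts and \eqref{eqn:top} give
\[ \sum_j\frac{u_j}2\log\frac{K^2}{\Gamma_j}\leq(1-s)\sum_ju_j\log K=(1-s)\om\sum_w\dim U_w+o(1). \]
Adding the last two inequalities proves \eqref{eqn:mu}, by the definition of $Z_j$.

Recall that $\Gamma_j=\la_j\mu_jK^{-n}$. Combining \eqref{eqn:system}, \eqref{eqn:mu} and Theorem \ref{thm:incidence}, we find
\[ \sum_j\log\Gamma_j\leq H(P\mid[P]_y)+y-n-ks(1-y)+(k-1)(1-s)y+O(\eta+\sqrt\om). \]
A value of $[P]_y$ confines $p_0$ to a cube of side $\de^{y-2}\leq R$. So $H(P\mid[P]_y)\leq\log\gamma+\alpha(2-y)$. By \eqref{eqn:top}, the left side is at least $\log\gamma+2s+2\eps$. Therefore
\[ 2s+2\eps\leq(1-y)\big(2\alpha-n-ks\big)+y\big(\alpha+k-n-(k-1)s\big)+O(\eta+\sqrt\om). \]
By \eqref{eqn:s}, the coefficients of $1-y$ and $y$ are both at most $2s$. This is a contradiction when $\eta$ and $\om$ are small enough, and Theorem \ref{thm:main} follows. \qed

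\end{document}
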